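\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Poi}{\operatorname{Poi}}
\newcommand{\aut}{\operatorname{aut}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\tH}{\widetilde{\mathbf{H}}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bo}{\mathbf{o}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\eps}{\varepsilon}
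\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}

\title{A central limit theorem for the matching number\\ of sparse random hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The matching number of a sparse random \emph{graph} has Gaussian fluctuations, by work of Pittel, of Krea\v{c}i\'c, and of Glasgow, Kwan, Sah and Sawhney. Beyond the subcritical regime, the proofs follow the Karp--Sipser algorithm, which finds a nearly maximum matching. For $k$-uniform \emph{hypergraphs} with $k\ge3$ the problem is NP-hard, and random instances are predicted to have a glassy phase.

We prove that for every $k\ge3$ and \emph{every} average degree $c>0$, the matching number of the random $k$-uniform hypergraph satisfies a central limit theorem with asymptotically linear variance. Up to $o(\sqrt n)$, its fluctuations are a linear combination of centered counts of small hypertrees. We also show that the limiting matching ratio is continuously differentiable in $c$. The proof needs no algorithm, no decay of correlations and no random weights. It combines an interpolation bound, obtained by adding vertices instead of edges, with a rigidity theorem for zero-temperature cavity fields.
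\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A \emph{matching} in a hypergraph $G$ is a set of pairwise disjoint edges, and the \emph{matching number} $\nu(G)$ is the largest size of a matching. Let $\bH\sim\cH_k(n,p)$ be the random hypergraph on $[n]$ in which each $k$-set is an edge independently with probability $p$. We study $\nu(\bH)$ in the sparse regime
\begin{equation}\label{eq:regime}
p\binom{n-1}{k-1}\longrightarrow c\in(0,\infty),
\end{equation}
where $c$ is the limiting average degree.

One edge changes $\nu$ by at most one, so $\Var\nu(\bH)=O(n)$. For $k=2$, Aronson, Frieze and Pittel \cite{AFP} asked whether the fluctuations are Gaussian, and the last cases were settled by Glasgow, Kwan, Sah and Sawhney \cite{GKSS}. We answer the same question for all $k\ge3$, where maximum matching is the NP-hard \emph{set packing} problem. Our contributions are as follows.
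\begin{enumerate}
\item We prove a central limit theorem (CLT) for $\nu(\bH)$ at every average degree, and likewise for the model with a fixed number of edges.
\item We identify the source of the fluctuations: $\nu(\bH)$ is well approximated by its projection onto hypertree counts.
\item We show that the limit of $\nu(\bH)/n$ has no first-order phase transition in $c$.
\end{enumerate}

\subsection{Problem setup and related works}

\subsubsection{Notation}

Throughout, $k\ge3$ and $c>0$ are fixed and \eqref{eq:regime} holds. We write $\sv(F)$, $\se(F)$ and $\aut(F)$ for the numbers of vertices, edges and automorphisms of $F$. A $k$-uniform hypergraph is a \emph{hyperforest} if its vertex--edge incidence graph is acyclic. It is a \emph{hypertree} if it is also connected and has an edge. If $F$ is $k$-uniform with $r$ components, then $\sv(F)-(k-1)\se(F)\le r$, with equality exactly for hyperforests. Hence
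\begin{equation}\label{eq:count}
n^{\sv(F)}p^{\se(F)}\asymp n^r \text{ for hyperforests},\qquad n^{\sv(F)}p^{\se(F)}=O(n^{r-1})\text{ otherwise}.
\end{equation}
Let $\xi_f$ be the indicator that $f$ is an edge of $\bH$. For $F$ without isolated vertices, the \emph{centered count} of $F$ is
\[
S_F=\sum_{F'}\ \prod_{f\in E(F')}(\xi_f-p),
\]
where $F'$ runs over the copies of $F$ in the complete $k$-uniform hypergraph. We put $S_\varnothing=1$. Finally, $\Delta_f\nu(G)=\nu(G\cup f)-\nu(G\setminus f)$, and $\Delta_F=\prod_{f\in E(F)}\Delta_f$.

\subsubsection{Leading-order behavior}

For graphs, Karp and Sipser \cite{KS} found the limit of $\nu/n$ by analyzing leaf removal. For hypergraphs, perfect matchings appear at logarithmic average degree \cite{JKV}. At bounded degree, the cavity analysis of Lucibello and Ricci-Tersenghi \cite{LR} predicts replica symmetry breaking after leaf removal begins to leave a large core.

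The main rigorous tool in such phases is the interpolation method \cite{Gue,FL,PT,BGT,Sal}. For several diluted spin glasses, the M\'ezard--Parisi formula for the limiting free energy has recently been proved \cite{OAI,Pan}. These results concern the leading order and do not identify the fluctuations.

\subsubsection{Central limit theorems}

For $k=2$, the CLT is due to Pittel \cite{Pit} for $c<1$, to Krea\v{c}i\'c \cite{Kre} for $c>e$, and to \cite{GKSS} for all $c\le e$. Cao \cite{Cao} gave a general CLT for optimization problems on sparse random graphs whose increments can be approximated locally. There are also CLTs for the logarithm of the number of solutions of random $2$-SAT \cite{2SAT}, based on Gibbs uniqueness, and for the free energy of the Ising ferromagnet \cite{Ising}, which uses correlation inequalities.

Closer to our problem, Yan \cite{Yan} proved a CLT for the maximum number of vertex-disjoint cliques in a random graph, in a regime sparse enough that this number can be compared with the total clique count. In our model, all components are small when $(k-1)c<1$, and standard methods then apply. We know of no earlier CLT for $\nu(\bH)$ with $k\ge3$ that covers all $c$, or that reaches the predicted glassy phase.

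\subsection{Statement of results}

\begin{theorem}\label{thm:clt}
For every $k\ge3$ and $c>0$ there is $\sigma=\sigma_k(c)\in(0,\infty)$ such that, under \eqref{eq:regime},
\[
\frac{\Var\nu(\bH)}n\to\sigma^2\qquad\text{and}\qquad\frac{\nu(\bH)-\E\nu(\bH)}{\sqrt n}\xrightarrow{d}\cN(0,\sigma^2).
\]
\end{theorem}

This follows from a more precise statement.

\begin{theorem}\label{thm:hajek}
For every hypertree $T$, the limit $\gamma_T=\lim_n\E[\Delta_T\nu(\bH)]$ exists and depends only on $T$ and $c$. Moreover,
\[
\lim_{L\to\infty}\limsup_{n\to\infty}\frac1n\,\E\bigg[\Big(\nu(\bH)-\E\nu(\bH)-\sum_{T:\,\se(T)\le L}\gamma_TS_T\Big)^2\bigg]=0,
\]
where $T$ runs over isomorphism classes of hypertrees.
\end{theorem}

The variance in Theorem \ref{thm:clt} is
\begin{equation}\label{eq:sigma}
\sigma^2=\sum_T\gamma_T^2\,\frac{(c\,(k-1)!)^{\se(T)}}{\aut(T)}.
\end{equation}
We write $\gamma=\gamma(c)$ for the coefficient of the hypertree with one edge. It is the limiting probability that a new random edge increases the matching number.

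\begin{corollary}\label{cor:fixed}
Let $\bH_{n,m}$ be uniform among $k$-uniform hypergraphs on $[n]$ with $m$ edges, where $km/n\to c$. Then $\sigma^2-c\gamma^2/k>0$ and
\[
\frac{\nu(\bH_{n,m})-\E\nu(\bH_{n,m})}{\sqrt n}\xrightarrow{d}\cN\big(0,\sigma^2-c\gamma^2/k\big).
\]
\end{corollary}

\begin{corollary}\label{cor:smooth}
The limit $\mu(c)=\lim_n\E\nu(\bH)/n$ exists and is continuously differentiable on $(0,\infty)$, with $\mu'(c)=\gamma(c)/k$.
\end{corollary}

Our arguments use compactness. They give no rate of convergence and no closed form for the $\gamma_T$, and we do not claim that $\E\nu(\bH)$ can be replaced by $\mu(c)n$ in Theorem \ref{thm:clt}.

\subsection{Proof ideas}

\subsubsection{H\'ajek projections}

We expand $\nu(\bH)$ in the orthogonal variables $S_F$, as in Janson \cite{Jan}. Because $\nu$ is Lipschitz, the terms in which $F$ is large or has a cycle are negligible. Hypertrees contribute Gaussians. Disconnected hyperforests contribute products of Gaussians, and the Lipschitz property does not exclude them: the maximum of two local statistics with the same mean is typically not Gaussian. To remove these terms, we show that the averaged increments of $\nu$ concentrate. Concentration of increments is also used to obtain a H\'ajek projection by Winstein \cite{Win}, for exponential random graphs, where the edge count alone suffices.

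\subsubsection{Interpolation over vertices}

The gain from a new \emph{edge} does not have the convexity that interpolation requires. A new \emph{vertex}, however, can serve only one of its edges, so its gain is a maximum of individual gains. The expected maximum of a Poisson sample is concave in the intensity. This gives an upper bound on $\nu$ in terms of an abstract environment, which we call a \emph{reservoir}. An Aizenman--Sims--Starr argument \cite{ASS} produces a reservoir for which the bound is sharp.

\subsubsection{Rigidity}

Now perturb the weights of the edges with a given local type. The sharp bound confines the density of these edges in a maximum matching to an interval. Its endpoints are the probabilities that such an edge lies in \emph{all} optimal matchings and in \emph{some} optimal matching. Since unweighted problems have many ties, the interval is usually nontrivial.

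The main step is to show that this weak information still determines all expected increments. We do so by testing the reservoir with large trees built from many rarely active constraints, in the manner of the tribes function of Ben-Or and Linial \cite{BL}.

\subsubsection{Key proposition}

The outcome of these arguments is the following.

\begin{proposition}\label{prop:key}
For every hypertree $T$ there is a number $\gamma_T$, depending only on $T$ and $c$, with the following property. Place $T$ on fixed vertices of $[n]$ and let $\bH^-=\bH-V(T)$. Then for every $k$-uniform $F$ without isolated vertices, including $F=\varnothing$,
\[
\E\big[(\Delta_T\nu(\bH)-\gamma_T)\,S_F(\bH^-)\big]=o\big(\|S_F(\bH^-)\|_2\big).
\]
\end{proposition}

\subsection{Outline of the paper}

Section \ref{sec:res} defines reservoirs and constructs them from finite hypergraphs. Section \ref{sec:rigid} proves the rigidity theorem. Section \ref{sec:inter} contains the interpolation bound and deduces the concentration of increments. Section \ref{sec:hajek} proves Proposition \ref{prop:key} and the main results. The only outside inputs are standard: the Efron--Stein inequality, and the Mecke formula and Poincar\'e inequality for Poisson processes \cite{LP}.

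\section{Gadgets and reservoirs}\label{sec:res}

\subsection{Gadgets}

In auxiliary constructions, edges may have any size, including zero, and carry positive weights, equal to $1$ unless specified. Then $\nu$ is the maximum weight of a matching. If a random construction puts a vertex twice in an edge, that edge cannot be used.

A \emph{gadget} is a finite weighted hypergraph $A$ with a distinguished set of vertices, called \emph{ports}. We write $A^\circ$ for the ports of $A$ with no edges, and $jA$ for $j$ disjoint copies of $A$.
\begin{itemize}
\item A \emph{forest} is a gadget with unit weights and acyclic incidence graph. A \emph{tree} is a connected forest with at least one edge.
\item A forest is \emph{uniform} if all edges have size $k$. It is \emph{standard} if, in addition, each port lies in exactly one edge.
\item A \emph{rooted} gadget has a distinguished \emph{edge}, called the root.
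\end{itemize}

Let $G$ be a hypergraph on $[n]$. To form $G+A$, take the disjoint union and give each port $x$ an independent $\Poi(c)$ number of \emph{links}. A link is a unit-weight edge consisting of $x$ and $k-1$ independent uniform vertices of $[n]$. When several gadgets are added, all links go to $[n]$. A \emph{star} is a single port with its links, and a \emph{heavy star} is a star with one extra link. Note that $\bH$ with $\ell$ stars added is within total variation distance $o(1)$ of $\cH_k(n+\ell,p)$.

An \emph{embedding} of a uniform forest $A$ in a hypergraph is an injection of its vertices that maps edges to edges, such that the images of non-ports lie in no other edge.

\begin{lemma}\label{lem:plant}
Let $A$ be a uniform forest and $\tH\sim\cH_k(n+\sv(A),p)$. Relabel the vertices of $\bH+A$ uniformly at random. The result, together with the position of $A$, is within total variation distance $o(1)$ of $\tH$ together with a uniformly chosen embedding of $A$. This remains true in each of the following variants.
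\begin{enumerate}[label=(\alph*)]
\item The number of links at each port is prescribed, and an embedding must map each port to a vertex in exactly that many other edges.
\item Vertices of $\bH$ and $\tH$ are independently blue with probability $\delta\in(0,1)$ and red otherwise, the ports of $A$ are red, its other vertices are blue, and embeddings preserve colors.
\end{enumerate}
\end{lemma}

\begin{proof}
Conditioned on a given injection being an embedding, $\tH$ is within $o(1)$ of $\bH+A$. So the relabeled pair is within $o(1)$ of $\tH$ biased by its number $Z$ of embeddings, together with a uniform embedding. If $A$ has $r$ components, then $\E Z\asymp n^r$. In $\E Z^2$, disjoint pairs of embeddings contribute $(1+o(1))(\E Z)^2$, and intersecting pairs contribute $O(n^{2r-1})$ by \eqref{eq:count}. Thus $Z/\E Z\to1$ in $L^2$, and the bias is negligible. The variants have the same proof.
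\end{proof}

\subsection{Reservoirs}

A \emph{reservoir} is an exchangeable random function $d$ on the finite subsets of $\mathbb N$ with
\[
d(\varnothing)=0,\qquad 0\le d(S\cup\{i\})-d(S)\le1.
\]
It represents the loss to the outside world when the ports in $S$ are taken from it. Label the ports of a gadget $A$ by distinct integers, and let $\partial M$ be the set of ports covered by a matching $M$ of $A$. For $F\subseteq E(A)$, let $A-F$ be $A$ without the edges in $F$. Define
\[
\Lambda(A)=\max_M\big(\mathrm{weight}(M)-d(\partial M)\big),\qquad g(A)=\E\Lambda(A),\qquad D_A(F)=\Lambda(A)-\Lambda(A-F).
\]

Let $R$ be a gadget with root $f$, and let $R^w$ be $R$ with the weight of $f$ changed to $w$. There is a random \emph{threshold} $Y_R\ge0$, a continuous function of $d$, such that
\begin{equation}\label{eq:threshold}
\Lambda(R^w)=\Lambda(R-f)+(w-Y_R)_+\qquad\text{for all }w>0.
\end{equation}
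The root is in every optimal matching if $Y_R<w$, and in none if $Y_R>w$.

\begin{definition}
A reservoir is \emph{pure} if the following hold for all gadgets $A,A'$ with rational weights.
\begin{enumerate}
\item[(S)] The vector $(D_{A\sqcup A'}(F))_{F\subseteq E(A)}$ has the same law as $(D_A(F))_{F\subseteq E(A)}$.
\item[(I)] For each edge $f$ of $A'$, the event $\{D_{A\sqcup A'}(f)>0\}$ is independent of $(D_{A\sqcup A'}(F))_{F\subseteq E(A)}$.
\item[(N)] For all $\ell$ and $S_0\subseteq[\ell]$, with positive probability $d(S)=|S\cap S_0|$ for all $S\subseteq[\ell]$.
\end{enumerate}
\end{definition}

Taking $F=E(A)$ in (S) shows that $g$ is additive over disjoint unions.

\subsection{A purifying perturbation}

Pure reservoirs arise from a small Poisson perturbation. The mechanism is the one behind stochastic stability \cite{AC} and the Ghirlanda--Guerra identities \cite{GG}.

A \emph{type} is either a gadget with rational weights, or a rooted gadget with rational weights together with a rational interval $J=[a,b]$, where $0<a<b$. We call the second kind \emph{variable}. Enumerate the types by $i\ge1$. For each variable type, let $\theta_i$ be an independent uniform point of its interval, and give its root the weight $\theta_i$. Let $M_i\ge1$ bound the number of vertices plus the total weight of type $i$, for root weights up to $b+1$. Put $\lambda_i=2^{-i}M_i^{-2}$.

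Given $N$ and $\theta=(\theta_i)$, the perturbation $\Pi$ consists of an independent $\Poi(N\lambda_i)$ number of copies of each type, with their links. One copy of type $i$ changes $\nu$ by at most $M_i$. So for fixed $G$ and $\theta$, using the Poincar\'e inequality for the second bound,
\begin{equation}\label{eq:small}
\E|\nu(G+\Pi)-\nu(G)|\le N,\qquad\Var\nu(G+\Pi)\le N.
\end{equation}

Consider a Poisson process of intensity $\lambda\kappa$, where $\kappa$ is a probability measure. Adding one point with law $h\,d\kappa$ gives a process with density $\lambda^{-1}\sum_xh(x)$, where $x$ runs over the points. This density has variance $\|h\|_2^2/\lambda$. Hence, uniformly in $G$ and $\theta$,
\begin{equation}\label{eq:stable}
d_{\mathrm{TV}}(G+\Pi+A,\ G+\Pi)=O_A(N^{-1/2})
\end{equation}
for every gadget $A$ with rational weights. The same holds for a heavy star, for which $h$ is the number of links divided by $c$.

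For fixed $(G,\theta,N)$, add $\ell$ stars to $G+\Pi$. For $S\subseteq[\ell]$, let $d_\ell(S)$ be the decrease of $\nu$ when the stars in $S$ are deleted. If $A$ has $\ell$ ports, then $\nu(G+\Pi+A)-\nu(G+\Pi+A^\circ)$ is $\Lambda(A)$ computed with $d_\ell$. Denote its mean by $g_N(A;G,\theta)$. Let $u_N(G,\theta)$ and $u_N^+(G,\theta)$ be the mean increases of $\nu(G+\Pi)$ when a star, respectively a heavy star, is added.

Let $\bM$ denote a uniformly random maximum-weight matching of the hypergraph under consideration. For a variable type $i$, let $Q_i$ be the number of roots of type $i$ in $\bM$. For $G+\Pi$, with $G$ and $\theta$ fixed, set
\[
\zeta_N(G,\theta)=\frac1N\sum_{i\text{ variable}}2^{-i}\,\E|Q_i-\E Q_i|.
\]

\begin{lemma}\label{lem:zeta}
As $N\to\infty$, we have $\sup_G\E_\theta\,\zeta_N(G,\theta)\to0$.
\end{lemma}

\begin{proof}
Fix $i$ and the other coordinates of $\theta$. Let $\Phi(t)$ be $\nu(G+\Pi)$ at $\theta_i=t$, and let $\bar\Phi=\E\Phi$. These functions are convex, $Q_i$ is a subgradient of $\Phi$, and the slopes of $\bar\Phi$ lie in $[0,N]$. Bound $Q_i$ and $\E Q_i$ by difference quotients and use \eqref{eq:small}. For small $h>0$ this gives
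\[
\E|Q_i-\E Q_i|\le\frac{3\sqrt N}h+\frac{\bar\Phi(t+h)-2\bar\Phi(t)+\bar\Phi(t-h)}h.
\]
The last term has integral at most $hN$ over $t\in J$. With $h=N^{-1/4}$, the average over $\theta_i$ is $O_i(N^{3/4})$. Since $\E|Q_i-\E Q_i|\le2N$, the lemma follows by dominated convergence.
\end{proof}

Call a sequence of triples $(G,\theta,N)$ \emph{admissible} if $N\to\infty$, $\sv(G)/N\to\infty$, $\zeta_N(G,\theta)\to0$, and at least a fraction $e^{-c}/2$ of the vertices of $G$ are isolated. Along a subsequence, each $d_\ell$ converges in law, $u_N\to u$ and $u_N^+\to u^+$. By \eqref{eq:stable} the limiting laws are consistent in $\ell$, so they define a reservoir $d$. We call $d$, with the numbers $u$ and $u^+$, a \emph{limit reservoir}.

\begin{proposition}\label{prop:pure}
Every limit reservoir is pure.
\end{proposition}

\begin{proof}
Property (S) follows from \eqref{eq:stable} applied to $A'$.

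For (N), suppose that the stars outside $S_0$ have no links, that each star in $S_0$ has one link, and that these links use distinct isolated vertices of $G$ untouched by $\Pi$. This has probability bounded below, and it implies the required closed condition on $d_\ell$.

For (I), let $w$ be the weight of $f$. Let $i$ be the variable type given by $(A',f)$ and an interval $[a,b]$ with $b<w$. Pass to a subsequence along which $\theta_i\to t$ and $\E Q_i/(N\lambda_i)\to\rho$. Let $\psi$ be a continuous $[0,1]$-valued function of the losses caused by deleting the sets $F\subseteq E(A)$. By the Mecke formula,
\[
\E\Big[\frac{Q_i}{N\lambda_i}\,\psi\Big]\ \text{ in }G+\Pi+A\qquad\text{equals}\qquad\E\big[\ind{f\in\bM}\,\psi\big]\ \text{ in }G+\Pi+A+(A')^{\theta_i}.
\]
In $G+\Pi$ we have $Q_i/(N\lambda_i)\to\rho$ in $L^1$ by admissibility. The same holds in $G+\Pi+A$, by \eqref{eq:stable} and boundedness in $L^2$. So the left side tends to $\rho\,\E\psi(D_A)$.

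Let $Y$ be the threshold of $f$ in $A\sqcup A'$, and let $D^t=(D_{A\sqcup(A')^t}(F))_{F\subseteq E(A)}$. Since $\ind{Y<a}\le\ind{f\in\bM}\le\ind{Y\le b}$, the portmanteau theorem gives, for the limit reservoir,
\[
\E\big[\ind{Y<a}\psi(D^t)\big]\le\rho\,\E\psi(D_A)\le\E\big[\ind{Y\le b}\psi(D^t)\big].
\]
Let $a\uparrow w$, keeping $a<b<w$. Both outer terms tend to $\E[\ind{Y<w}\psi(D^w)]$, and the case $\psi=1$ shows that $\rho\to\P[Y<w]$. Together with (S) and \eqref{eq:threshold}, this is (I).
\end{proof}

\subsection{Removing the perturbation}

A uniformly bounded sequence $\chi=\chi_n$ of isomorphism-invariant functions of hypergraphs is \emph{slow} if $\chi(\bH+A)-\chi(\bH)\to0$ in probability for every uniform forest $A$. In what follows, $\theta$ is random and independent of $\bH$.

\begin{lemma}\label{lem:invisible}
Fix $N$. If $A$ is a uniform forest and $\chi$ is slow, then as $n\to\infty$,
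\[
\E\big[(\nu(\bH+A)-\nu(\bH))\chi(\bH)\big]=\E\big[(\nu(\bH+\Pi+A)-\nu(\bH+\Pi))\chi(\bH)\big]+o(1).
\]
The same holds when $A$ is a heavy star and $\chi=1$.
\end{lemma}

\begin{proof}
Put
\[
b_j=\E\big[(\nu(\bH+\Pi+(j+1)A)-\nu(\bH+\Pi+jA))\chi(\bH)\big].
\]
The function $\Psi(G)=\chi(G)\,\E[\nu(G+\Pi+A)-\nu(G+\Pi)]$ is bounded and isomorphism-invariant. With high probability the links of $\Pi$ and $A$ miss any fixed finite set of vertices. Since $\chi$ is slow, it follows that
\[
b_j=\E\Psi(\bH+jA)+o(1),\qquad b_0=\E\Psi(\bH+A_j)+o(1),
\]
where $A_j$ consists of $j\sv(A)$ isolated non-ports. Lemma \ref{lem:plant} now gives $b_j=b_0+o(1)$. For heavy stars, use variant (a) and average over the numbers of links.

The same holds for the numbers $b_j'$ defined without $\Pi$. By telescoping, $|\sum_{j<J}(b_j-b_j')|\le2N\|\chi\|_\infty$, as in \eqref{eq:small}. Hence $\limsup_n|b_0-b_0'|\le2N\|\chi\|_\infty/J$ for every $J$.
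\end{proof}

\section{Rigidity of pure reservoirs}\label{sec:rigid}

For a rooted tree $R$, define the interval
\[
I_d(R)=\big[\,\P[Y_R<1],\ \P[Y_R\le1]\,\big].
\]

\begin{theorem}\label{thm:rigid}
Let $d$ and $\tilde d$ be pure reservoirs such that $I_d(R)\cap I_{\tilde d}(R)\ne\varnothing$ for every standard rooted tree $R$. Then $g(A)=\tilde g(A)$ for every forest $A$.
\end{theorem}

In this section all reservoirs are pure, all weights are rational, and a tilde marks quantities computed with $\tilde d$. For a gadget $R$ with root $f$, put
\[
X_R=D_R(f),\qquad a(R)=\E X_R,\qquad\pi(R)=\P[X_R>0],\qquad q_x(R)=\P[X_R\le x],
\]
and $q=q_0=1-\pi$. We first show that the intervals determine $\pi$, and then that $\pi$ determines $a$.

\subsection{Operations on gadgets}

The \emph{join} $R\oplus R'$ is obtained from $R\sqcup R'$ by adding one new non-port vertex to both roots. Its root is that of $R$. Let $X$ and $X'$ be the losses from deleting the respective roots in $R\sqcup R'$. By (S) they have the laws of $X_R$ and $X_{R'}$. By (I), $\{X>0\}$ is independent of $X'$, and $\{X'>0\}$ is independent of $X$.

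A matching of the join omits at least one of the two roots, so $\Lambda(R\oplus R')=\Lambda(R\sqcup R')-\min(X,X')$. Therefore
\begin{equation}\label{eq:join}
X_{R\oplus R'}=(X-X')_+,\qquad a(R)-a(R\oplus R')=K(R,R'):=\E\min(X,X').
\end{equation}

For a finite list $\cF$ of rooted trees, $R\oplus\cF$ is obtained by joining each member to the root of $R$. The order is irrelevant. Let $\bo$ be the rooted tree consisting of one empty edge, so that $X_\bo=1$. Put
\[
\varphi_\cF(w)=\pi(\bo^w\oplus\cF)=\P[Y_{\bo\oplus\cF}<w].
\]

\begin{lemma}\label{lem:rate}
If $U$ has root weight $w$ and $\cF=(R_1,\dots,R_m)$, then for rational $x>0$,
\begin{equation}\label{eq:product}
\pi(U)\prod_iq(R_i)\le\pi(U\oplus\cF)\le\sum_{J\subseteq[m],\ |J|<w/x}\ \prod_{i\notin J}q_x(R_i).
\end{equation}
In particular, $\varphi_{j\cF}(w)^{1/j}\to\prod_iq(R_i)$ as $j\to\infty$, for every $w>0$.
\end{lemma}

\begin{proof}
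By \eqref{eq:join}, $\pi(U\oplus R)=\P[X>X']$. This is at least $\P[X>0,X'=0]$ and at most $\P[X>0,X'\le x]+\P[X>x]$. Thus
\[
q(R)\pi(U)\le\pi(U\oplus R)\le q_x(R)\pi(U)+\pi(U^{w-x}),
\]
where the last term is zero if $w\le x$. Iterating gives \eqref{eq:product}. For the list $j\cF$, the sum has polynomially many terms, and each omits a bounded number of factors. Take $j$th roots, let $j\to\infty$, and then let $x\downarrow0$.
\end{proof}

Joins create large edges. The next lemma removes them by the usual degree reduction for independent sets. It is the only place where we need $k\ge3$.

\begin{lemma}\label{lem:standard}
For each rooted tree $R$ whose root has at most $k$ vertices, there is a standard rooted tree with the same threshold for every $d$.
\end{lemma}

\begin{proof}
We use three operations. Each preserves trees and changes $\Lambda(R^w)$ by a constant that depends on neither $w$ nor $d$.

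First, turn a port $x$ into a non-port, and add edges $\{x,y\}$ and $\{y,x'\}$, where $y$ is a new vertex and $x'$ is the new port. If the old edges leave $x$ uncovered, it is optimal to use $\{x,y\}$. Otherwise it is optimal to use $\{y,x'\}$, since the increments of $d$ are at most $1$. So $\Lambda$ increases by $1$.

Second, replace a non-root edge $\{v_1,\dots,v_s\}$ with $s>k$ by the three edges $\{v_1,v_2,y\}$, $\{y,z\}$ and $\{z,v_3,\dots,v_s\}$, where $y$ and $z$ are new. Some optimal matching uses either both outer edges or the middle one, so again $\Lambda$ increases by $1$.

Apply the first operation once to every port, and repeat the second until all edges have size at most $k$. Finally, pad the small edges with new non-port vertices.
\end{proof}

\begin{lemma}\label{lem:sure}
If $R$ is a rooted tree with $q(R)=0$, then $X_R=1$ almost surely.
\end{lemma}

\begin{proof}
When $d(S)=|S\cap S_0|$, the value $\Lambda$ of a forest is the largest size of a matching that avoids $S_0$. So (N) and $q(R)=0$ imply that, for every set $S_0$ of ports, the root $f$ lies in every largest matching avoiding $S_0$.

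Given a matching $M$ of $R-f$, let $S_0$ be the set of ports that it does not cover. We obtain a matching $M'$ of $R$ with $|M'|\ge|M|+1$ and $\partial M'\subseteq\partial M$. As $d$ is increasing, $\Lambda(R)\ge\Lambda(R-f)+1$.
\end{proof}

\subsection{The intervals determine $\pi$}

\begin{lemma}\label{lem:pi}
Under the hypothesis of Theorem \ref{thm:rigid}, $\pi(R)=\tilde\pi(R)$ for every rooted tree $R$.
\end{lemma}

\begin{proof}
Let $U_j=\bo\oplus jR$, $W_j=\bo\oplus U_j$ and $Z_j=\bo\oplus(W_j,W_j)$. By \eqref{eq:join} we have $X_{W_j}=1-X_{U_j}$. Hence
\[
q(W_j)=\P[Y_{U_j}=0]=\lim_{w\downarrow0}\varphi_{jR}(w)\ge q(R)^j,
\]
and \eqref{eq:product} gives $\P[Y_{Z_j}<1]\ge q(R)^{2j}$.

The threshold $Y_{Z_j}$ is the loss from deleting both roots in $W_j\sqcup W_j$. Deleting them one after the other writes it as a sum of two variables, each with the law of $X_{W_j}$ by (S). Applying this to $\tilde d$, we get
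\[
\P[\tilde Y_{Z_j}\le1]\le2\,\P[\tilde X_{W_j}\le1/2]\le2\tilde\varphi_{jR}(1).
\]
The root of $Z_j$ has two vertices, so by Lemma \ref{lem:standard} the hypothesis applies to $Z_j$. It gives $q(R)^{2j}\le2\tilde\varphi_{jR}(1)$, and Lemma \ref{lem:rate} yields $q(R)^2\le\tilde q(R)$.

It follows that $\tilde\pi(R)\le2\pi(R)$ for \emph{every} rooted tree $R$. For the tree $U_j$, this says $\tilde\varphi_{jR}(1)\le2\varphi_{jR}(1)$. Taking $j$th roots once more gives $\tilde q(R)\le q(R)$. The reverse inequality holds by symmetry.
\end{proof}

\subsection{The function $\pi$ determines the increments}

For $\pi(R)>0$ put $\tau(R)=a(R)/\pi(R)$. Define
\[
\tau_*=\inf_{R,R'}\frac{K(R,R')}{\pi(R)\pi(R')},
\]
where the infimum is over rooted trees with $\pi>0$. We first construct a single sequence of test trees that works for both reservoirs.

\begin{lemma}\label{lem:test}
Suppose that $\pi=\tilde\pi$ on rooted trees. There are rooted trees $U_m$ such that, for every rational $w\in(0,1]$ and for each of the two reservoirs,
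\[
\pi(U_m^w)>0\qquad\text{and}\qquad\limsup_{m\to\infty}\tau(U_m^w)\le\tau_*.
\]
\end{lemma}

\begin{proof}
Let $\cF$ be a list of trees with $q>0$, and let $U=\bo^w\oplus\cF$. Then $\pi(U)>0$ by \eqref{eq:product}. For a rooted tree $R$, let $X_0$ and $X$ be the losses of the two roots in $U\sqcup R$. By \eqref{eq:join} and (I),
\begin{equation}\label{eq:eps}
\eps_\cF(R,w):=\frac{\P[0<X<X_0]}{\pi(U)}=\frac{\varphi_{(\cF,R)}(w)}{\varphi_\cF(w)}-q(R).
\end{equation}
We claim that there are lists $\cF_m$ with $\eps_{\cF_m}(R,w)\to0$ for all $R$, all rational $w\in(0,1]$, and both reservoirs.

If $q(R)=0$, then $\eps_\cF(R,w)=0$ by Lemma \ref{lem:sure}. So take the first $m$ trees $R_1,\dots,R_m$ with $q>0$ and the first $m$ rationals $w\in(0,1]$, in fixed enumerations. For $\mathbf j\in\mathbb Z_{\ge0}^m$, let $\cF(\mathbf j)$ contain $j_i$ copies of $R_i$. Let $h(\mathbf j)$ be the sum, over these $w$ and both reservoirs, of
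\[
\log\frac{\varphi_{\cF(\mathbf j)}(w)}{\prod_iq(R_i)^{j_i}}.
\]
Increasing $j_i$ by one increases each summand by $\log(1+\eps_{\cF(\mathbf j)}(R_i,w)/q(R_i))\ge0$. Also $h(\mathbf 0)=0$, and $h(J,\dots,J)=o(J)$ by Lemma \ref{lem:rate}. So the sum of the $m$ increments of $h$ has average $o(1)$ over the box $\{0,\dots,J-1\}^m$ as $J\to\infty$. Some $\mathbf j$ therefore makes all these $\eps$ smaller than $1/m$. This proves the claim.

Set $U_m=\bo\oplus\cF_m$. Fix rooted trees $R,R'$ with $\pi>0$, and let $X_0,X,X'$ be the losses of the three roots in $U_m^w\sqcup R\sqcup R'$. Since $X_0\le1$,
\[
X_0\ind{X>0,\,X'>0}\le\min(X,X')\ind{X_0>0}+\ind{0<X<X_0}+\ind{0<X'<X_0}.
\]
Take expectations and use (S), (I) and \eqref{eq:eps}:
\[
a(U_m^w)\,\pi(R)\pi(R')\le\pi(U_m^w)\big(K(R,R')+\eps_{\cF_m}(R,w)+\eps_{\cF_m}(R',w)\big).
\]
Divide by $\pi(U_m^w)\pi(R)\pi(R')$, let $m\to\infty$, and take the infimum over $R$ and $R'$.
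\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
By Lemma \ref{lem:pi}, $\pi=\tilde\pi$ on rooted trees. Take $U_m$ from Lemma \ref{lem:test}, and for a rooted tree $R$ put
\[
\Sigma_m(R)=\sum_{j\ge0}\pi(R\oplus jU_m).
\]
The terms decay exponentially by \eqref{eq:product}, and the sum is the same for both reservoirs. We show that, for each reservoir,
\begin{equation}\label{eq:wald}
a(U_m)\,\Sigma_m(R)\longrightarrow a(R).
\end{equation}

Write $U=U_m$ and $R_j=R\oplus jU$. Since $a(R_j)\le\pi(R_j)\to0$, \eqref{eq:join} gives $a(R)=\sum_jK(R_j,U)$. By (I) we have $K(R_j,U)\le\pi(R_j)a(U)$, and so $a(R)\le a(U)\Sigma_m(R)$. For the other direction there are two cases.

\medskip\noindent\emph{Case $\tau_*>0$.} By definition, $K(R_j,U)\ge\tau_*\pi(R_j)\pi(U)$. Summing over $j$ gives
\[
a(U)\Sigma_m(R)\le\frac{\tau(U)}{\tau_*}\,a(R),
\]
and \eqref{eq:wald} follows from Lemma \ref{lem:test}.

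\medskip\noindent\emph{Case $\tau_*=0$.} Fix a rational $x\in(0,1)$. In $R_j\sqcup U$, let $f$ be the root of $R_j$, and let $X,X'$ be the losses of the roots of $R_j$ and $U$. Let $V_0$ be the best value of a matching that avoids $f$. Let $V_1$ be the best value of one that contains $f$, and $V_1'$ the best value of one that contains $f$ and avoids the root of $U$. On $\{X>0\}$ we have $V_1>V_0$ and $X'\le V_1-V_1'$.

Now raise the weight of $f$ by $x$. On the same event, the loss caused by joining the two roots becomes
\[
(V_1+x)-\max(V_1'+x,\,V_0)=\min(V_1-V_1',\ V_1+x-V_0)\ge\min(X',x).
\]
By (I), $K(R_j^{1+x},U)\ge\pi(R_j)\,\E\min(X_U,x)$. Summing over $j$ and using \eqref{eq:join},
\[
a(R)+x\ge a(R^{1+x})\ge\Sigma_m(R)\,\E\min(X_U,x).
\]
By \eqref{eq:threshold}, Markov's inequality and Lemma \ref{lem:test},
\[
a(U)-\E\min(X_U,x)=a(U^{1-x})=\tau(U^{1-x})\,\P[X_U>x]\le\frac{\tau(U^{1-x})}x\,a(U)=o(a(U)).
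\]
So $\limsup_ma(U_m)\Sigma_m(R)\le a(R)+x$. Letting $x\downarrow0$ proves \eqref{eq:wald}.

\medskip
Since $a(\bo)=1$, \eqref{eq:wald} gives
\[
a(R)=\lim_m\frac{\Sigma_m(R)}{\Sigma_m(\bo)}=\tilde a(R).
\]
Finally, $g(R)=a(R)+g(R-f)$ for a tree with root $f$, and $g$ is additive. Induction on the number of edges gives $g=\tilde g$ on all forests.
\end{proof}

\section{Interpolation and concentration of increments}\label{sec:inter}

\subsection{The interpolation bound}

Let $B$ be a gadget with rational weights at most $2$ and with $L$ ports, each in exactly one edge. Throw the ports independently and uniformly into $r$ bins, and merge each bin into a vertex. Let $V(B,r)$ be the expected matching number of the result.

\begin{lemma}\label{lem:inter}
For every limit reservoir,
\[
V(B,r)\le g(B)+\frac Lc\big(u-c(u^+-u)\big)+O\big(1+L^{2/3}+|L-cr|\big),
\]
where the implied constant depends only on $c$.
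\end{lemma}

\begin{proof}
We may assume that $L$ is large. We keep a supply of unused ports during the interpolation, as in Salez \cite{Sal}.

Take a triple $(G,\theta,N)$ and start from $(G+\Pi)\sqcup B$, with all ports of $B$ \emph{unused}. An edge with an unused port cannot be in a matching. The \emph{instruction} $(i,j)$ creates a new vertex, merges it with $i$ uniformly chosen unused ports, and gives it $j$ links. Consider two laws for an instruction:
\[
\begin{array}{c|cc}
&\text{with probability }\frac1{1+c}&\text{with probability }\frac c{1+c}\\\hline
\mathrm I&(\Poi(c),\,0)&(0,\,1+\Poi(c))\\
\mathrm{II}&(0,\,\Poi(c))&(1,\,\Poi(c))
\end{array}
\]
Each uses $c/(1+c)$ ports on average. Carry out $t=\lfloor(1+c)(L-2L^{2/3})/c\rfloor$ independent instructions, each with law I or II. If they demand more than $L$ ports in total, do nothing. The law of the outcome does not depend on their order. Except with probability $\exp(-\Omega(L^{1/3}))$, at least $L^{2/3}$ ports remain unused. The instructions change $\nu$ by at most $2t$, so this exception is negligible.

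Change the law of one instruction from I to II. Perform this instruction last, and condition on the current hypergraph. The \emph{gain} of an unused port, or of a new link, is the increase of $\nu$ when it alone is given a new vertex. Gains lie in $[0,2]$. A matching covers the new vertex at most once, so an instruction increases $\nu$ by the \emph{largest} gain among its ports and links.

Let $s=s(x)$ be the fraction of unused ports with gain greater than $x$. Let $\rho=\rho(x)$ be the probability that a new link has gain greater than $x$. The instruction $(i,j)$ increases $\nu$ on average by
\[
\int_0^2\big(1-(1-s)^i(1-\rho)^j\big)\,dx+O(i^2L^{-2/3}),
\]
where the error comes from sampling without replacement. Up to $O(L^{-2/3})$, the mean increase under II minus that under I is therefore
\[
\frac1{1+c}\int_0^2\big(e^{-cs}-e^{-c\rho}+c(s-\rho)e^{-c\rho}\big)\,dx.
\]
This is nonnegative by convexity of the exponential. After $t$ such changes, we see that the expected value of $\nu$ with all laws I is at most that with all laws II, plus $O(L^{1/3})$.

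With all laws II, we obtain $G+\Pi+B$ and $\lfloor L/c\rfloor$ further stars, up to an expected $O(L^{2/3})$ vertices. With all laws I, we obtain two disjoint pieces. One is $G+\Pi$ with $L+O(L^{2/3})$ heavy stars. The other is $B$ with all but $O(L^{2/3})$ ports thrown uniformly into $L/c+O(L^{2/3})$ bins. These errors are also in expectation. The second piece can be coupled with the model defining $V(B,r)$ by moving an expected $O(L^{2/3}+|L-cr|)$ ports, and each move changes $\nu$ by at most $2$.

Subtract $\E\nu(G+\Pi)$ and pass to the limit along the admissible sequence, with $B$ fixed. By \eqref{eq:stable}, the contributions of the stars add up, and we get
\[
V(B,r)+Lu^+\le g(B)+Lu+\frac Lcu+O\big(L^{2/3}+|L-cr|\big).\qedhere
\]
\end{proof}

\subsection{Cutting the hypergraph into gadgets}

Fix $\delta\in(0,1)$ with $(k-1)c\delta<1$. Give the vertices of $\bH$ independent uniform labels in $[0,1]$. For $t\le\delta$, form the gadget $B_t$ by \emph{cutting} each vertex with label greater than $t$, that is, replacing it by a separate port in each of its edges. Call a vertex blue if its label is at most $\delta$, and red otherwise.

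The component in $B_t$ of a uniformly random edge, rooted at that edge, converges in law to a standard tree $\bT_t$. In this tree, each new vertex is a port with probability $1-t$, and otherwise has $\Poi(c)$ further edges. The exploration is subcritical, so component sizes have uniform exponential tails.

For a standard rooted tree $R$, let $E_R$ be the set of edges whose rooted component in $B_\delta$ is isomorphic to $R$. Let $O$ be the orbit of the root under the automorphisms of the unrooted gadget. For rational $|\eta|<1$, let $R_\eta$ be $R$ with weight $1+\eta$ on $O$, and let $\nu_\eta$ be the matching number of $\bH$ with weight $1+\eta$ on $E_R$.

Changing one edge alters $E_R$ in $O_R(1)$ edges, and changing the color of $v$ alters it in $O_R(\deg v)$ edges. By the Efron--Stein inequality, $|E_R|$ and $\nu_\eta$ have variance $O_R(n)$. In particular,
\[
|E_R|/n\to s_R:=\frac ck\,\P[\bT_\delta\cong R]>0\qquad\text{in probability}.
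\]
For a limit reservoir, define
\begin{equation}\label{eq:P}
\cP=\frac ck\,\E\Big[\frac{g(\bT_\delta)}{\se(\bT_\delta)}\Big]+(1-\delta)\big(u-c(u^+-u)\big).
\end{equation}

\begin{corollary}\label{cor:upper}
For every limit reservoir, and all $R$ and $\eta$ as above,
\[
\limsup_n\frac{\E\nu_\eta}n\le\cP+s_R\,\frac{g(R_\eta)-g(R)}{|O|}.
\]
\end{corollary}

\begin{proof}
By changing $o(n)$ edges in expectation, we may replace $\bH$ by $\lfloor cn/k\rfloor$ independent uniform $k$-tuples of vertices. In that model, given $B_\delta$ and the colors, the ports are placed on the red vertices independently and uniformly. There are $(1-\delta)cn+o(n)$ ports and $(1-\delta)n+o(n)$ red vertices, with errors in $L^1$. Apply Lemma \ref{lem:inter} to $B_\delta$ with its new weights.

By additivity, the unweighted value $g(B_\delta)$ is the sum over all edges of $g(C)/\se(C)\in[0,1]$, where $C$ is the component of the edge. Its mean divided by $n$ tends to the first term of \eqref{eq:P}. The new weights add $(|E_R|/|O|)(g(R_\eta)-g(R))$.
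\end{proof}

\subsection{An optimal reservoir}

\begin{proposition}\label{prop:optimal}
The limit $\mu(c)=\lim_n\E\nu(\bH)/n$ exists, and some limit reservoir $d^*$ has $\cP=\mu(c)$.
\end{proposition}

\begin{proof}
Different sequences satisfying \eqref{eq:regime} change $\E\nu$ by $o(n)$, so take $p=p_n=c/\binom{n-1}{k-1}$. Let $\underline\mu=\liminf_n\E\nu(\bH)/n$. By Corollary \ref{cor:upper} with $\eta=0$, it suffices to find a limit reservoir with $\cP\le\underline\mu$.

We use the following fact several times. In $\cH_k(n+j,p)$, the joint law of the losses from deleting subsets of a fixed finite vertex set does not depend on the fixed integer $j$, up to $o(1)$ in total variation. This is Lemma \ref{lem:plant} for isolated non-ports, combined with exchangeability.

\medskip\noindent\emph{Step 1: adding one vertex.} Let $\alpha_n$ be the mean loss from deleting a vertex of $\bH$, and let $\beta_n=\E\Delta_f\nu(\bH)$. To pass from $n$ to $n+1$, first add a vertex, and then lower $p_n$ to $p_{n+1}$. The derivative of $\E\nu$ in $p$ is $\binom{n+1}k\E\Delta_f\nu$. We have $\binom{n+1}k(p_n-p_{n+1})\to c(k-1)/k$, and all the intermediate models are within $o(1)$ in total variation. So $\E\nu$ increases by
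\[
\alpha_n-\frac{c(k-1)}k\beta_n+o(1).
\]
By Ces\`aro averaging, there is a subsequence along which $\alpha_n\to\alpha$, $\beta_n\to\beta$ and
\begin{equation}\label{eq:ass}
\alpha-\frac{c(k-1)}k\beta\le\underline\mu.
\end{equation}
We may also assume that $\bar g(A)=\lim\E[\nu(\bH+A)-\nu(\bH+A^\circ)]$ exists along it for all uniform forests $A$. By Lemma \ref{lem:invisible}, for each fixed $N$ and along this subsequence,
\begin{equation}\label{eq:means}
\E g_N(A;\bH,\theta)\to\bar g(A),\qquad\E u_N(\bH,\theta)\to\alpha,\qquad\E u_N^+(\bH,\theta)\to\alpha+\beta.
\end{equation}
By \eqref{eq:stable}, $g_N$ is additive up to $O(N^{-1/2})$. Hence $\bar g$ is additive.

\medskip\noindent\emph{Step 2: a cavity identity.} We claim that
\begin{equation}\label{eq:cavity}
\frac ck\,\E\Big[\frac{\bar g(\bT_\delta)}{\se(\bT_\delta)}\Big]=\frac ck\beta+\delta(\alpha-c\beta).
\end{equation}
Fix $t\le\delta$, and let $U$ be the limiting component in $B_t$ of an uncut vertex $z$. Cutting $z$ splits $U$ into a $\Poi(c)$ number of independent, identically distributed trees $T_i$. Let $f_i$ be the edge of $T_i$ that contained $z$.

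Explore the component of $z$ in $\bH$ by revealing the edges at its uncut vertices. What remains is a binomial hypergraph on the other vertices, and with high probability the ports are distinct vertices of it. So the mean loss from deleting $z$ can be computed in two ways. The same applies to the mean gain from a new edge, exploring from that edge with one of its vertices declared cut. We obtain
\[
\alpha=\E\Big[\bar g(U)-\sum_i\bar g(T_i-f_i)\Big],\qquad\beta=\E\big[\bar g(T_1)-\bar g(T_1-f_1)\big].
\]
Hence $\E[\bar g(U)-\sum_i\bar g(T_i)]=\alpha-c\beta$ for every $t\le\delta$.

Let $\bar g(B_t)$ be the sum of $\bar g$ over the tree components of $B_t$. It jumps when $t$ passes the label of a vertex. Given that this label is $t$, the mean jump tends to $\alpha-c\beta$, and the jump is bounded by the number of edges in the merged component. By dominated convergence,
\[
\frac1n\E\big[\bar g(B_\delta)-\bar g(B_0)\big]\to\delta(\alpha-c\beta).
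\]
The gadget $B_0$ consists of isolated edges with $k$ ports, each with $\bar g=\beta$. This proves \eqref{eq:cavity}.

\medskip\noindent\emph{Step 3: selection.} Define $\cP_N(G,\theta)$ by \eqref{eq:P} with $g_N,u_N,u_N^+$ in place of $g,u,u^+$. It is uniformly bounded. By \eqref{eq:ass}--\eqref{eq:cavity}, for each $N$ the mean $\E\cP_N(\bH,\theta)$ converges along the subsequence to a number at most $\underline\mu$.

Let $n\to\infty$ and then $N\to\infty$. By Lemma \ref{lem:zeta}, with probability tending to one $\zeta_N(\bH,\theta)=o(1)$ and $\bH$ has at least $e^{-c}n/2$ isolated vertices. We can therefore choose an admissible sequence with $\limsup\cP_N\le\underline\mu$. Any of its limit reservoirs has $\cP\le\underline\mu$, by dominated convergence.
\end{proof}

We fix one such $d^*$, depending only on $k$ and $c$, and denote its mean function by $g^*$.

\subsection{Concentration of increments}

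\begin{lemma}\label{lem:density}
Let $R$ be a standard rooted tree and $\eps>0$. With high probability, for every matching $M$ of $\bH$ with $|M|\ge\nu(\bH)-\sqrt n$, the ratio $|M\cap E_R|/|E_R|$ is within $\eps$ of $I_{d^*}(R)$.
\end{lemma}

\begin{proof}
We have $|M|+\eta|M\cap E_R|\le\nu_\eta$. By Corollary \ref{cor:upper}, Proposition \ref{prop:optimal} and the variance bounds, for fixed $\eta$ and with high probability, all such $M$ satisfy
\[
\eta\,\frac{|M\cap E_R|}{|E_R|}\le\frac{g^*(R_\eta)-g^*(R)}{|O|}+o(1).
\]
The right derivative of $\Lambda(R_\eta)$ at $0$ is at most the number of edges of $O$ that lie in some optimal matching. The left derivative is at least the number that lie in all of them. So both one-sided derivatives of $g^*(R_\eta)/|O|$ at $0$ belong to $I_{d^*}(R)$. Take one small $\eta$ of each sign.
\end{proof}

\begin{proposition}\label{prop:conc}
For every forest $A$,
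\[
\lim_{N\to\infty}\limsup_{n\to\infty}\E\big|g_N(A;\bH,\theta)-g^*(A)\big|=0.
\]
\end{proposition}

\begin{proof}
Let $R$ be a standard rooted tree with $\ell$ ports. Let $\kappa_N(R;G,\theta)$ be the distance between $I_{d^*}(R)$ and the interval $I_{d_\ell}(R)$ belonging to $(G,\theta,N)$. We first show that
\begin{equation}\label{eq:kappa}
\lim_{N\to\infty}\limsup_{n\to\infty}\E\,\kappa_N(R;\bH,\theta)=0.
\end{equation}

Fix $j$ and $N$. In $\bH+\Pi+jR$, let $\omega$ be the fraction of the $j$ new roots that lie in $\bM$. By Lemma \ref{lem:plant}(b), up to $o(1)$ in total variation we may generate $\omega$ from $\tH+\Pi$ and a uniform colored embedding of $jR$ in $\tH$. The roots of this embedding are within $o(1)$ of $j$ independent uniform elements of the set $E_R$ of $\tH$. Indeed, with high probability the components of such elements are disjoint and have their ports at distinct vertices, and every such $j$-tuple comes from the same number of embeddings.

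The edges of $\bM$ in $\tH$ form a matching of size $\nu(\tH)-O_\P(1)$. So Lemma \ref{lem:density} gives
\[
\E\operatorname{dist}\big(\omega,I_{d^*}(R)\big)\le j^{-1/2}+o(1).
\]
By Jensen's inequality, the same bound holds for $\E[\omega\mid\bH,\theta]$. By symmetry, this conditional mean is the probability that the first root lies in $\bM$. Absorbing the other $j-1$ copies into $\Pi$ by \eqref{eq:stable}, we see that it is within $O_{j,R}(N^{-1/2})$ of $I_{d_\ell}(R)$. Letting $n$, then $N$, then $j$ tend to infinity proves \eqref{eq:kappa}.

Suppose now that the proposition fails for $A$. Since $g_N$ is bounded, there are $\eps>0$ and arbitrarily large $N$ for which
\[
\limsup_n\P\big[|g_N(A;\bH,\theta)-g^*(A)|>\eps\big]>\eps.
\]
By \eqref{eq:kappa}, Lemma \ref{lem:zeta} and a diagonal argument, there is an admissible sequence along which $|g_N(A;G,\theta)-g^*(A)|>\eps$ and $\kappa_N(R;G,\theta)\to0$ for every $R$. Let $d$ be one of its limit reservoirs, so that $|g(A)-g^*(A)|\ge\eps$.

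By the portmanteau theorem, $I_d(R)$ contains all limit points of the intervals $I_{d_\ell}(R)$. It therefore meets $I_{d^*}(R)$ for every $R$. Both reservoirs are pure by Proposition \ref{prop:pure}, so Theorem \ref{thm:rigid} gives $g(A)=g^*(A)$. This is a contradiction.
\end{proof}

Apply Lemma \ref{lem:invisible} to $A$ and $A^\circ$, and then let $N\to\infty$ using Proposition \ref{prop:conc}. We conclude that for every uniform forest $A$ and every slow $\chi$,
\begin{equation}\label{eq:increments}
\E\big[\big(\nu(\bH+A)-\nu(\bH+A^\circ)-g^*(A)\big)\,\chi(\bH)\big]\longrightarrow0.
\end{equation}

\section{H\'ajek projection and the central limit theorem}\label{sec:hajek}

\subsection{Centered counts are slow}

\begin{lemma}\label{lem:slow}
Let $s_n=\|S_F(\bH)\|_2$, and define $S_F$ on other vertex sets using the same $p$. For each $M>0$, the function $S_F/s_n$ truncated to $[-M,M]$ is slow.
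\end{lemma}

\begin{proof}
Let $A$ be a uniform forest. Extend $\bH$ to $\tH\sim\cH_k(n+\sv(A),p)$, and place $A$ on the new vertices. By orthogonality, $\|S_F(\tH)-S_F(\bH)\|_2^2=O(s_n^2/n)$. For the hyperforest $A'$ formed by any nonempty set of edges of $A$, orthogonality and \eqref{eq:count} give
\[
\|\Delta_{A'}S_F(\tH)\|_2^2=O\big(n^{\sv(F)-\sv(A')}p^{\se(F)-\se(A')}\big)=O(s_n^2/n).
\]
With high probability $\tH$ contains no edge of $A$, and then $S_F(\tH\cup A)-S_F(\tH)=\sum_{A'}\Delta_{A'}S_F(\tH)$. So $S_F(\tH\cup A)-S_F(\bH)=o_\P(s_n)$.

This remains true given that the non-ports of $A$ are isolated in $\tH$, since that event has probability bounded below. Under this conditioning, $\tH\cup A$ is within $o(1)$ of $\bH+A$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Regard each $A\subseteq E(T)$ as a uniform forest on $V(T)$ in which every vertex is a port. Define
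\[
\gamma_T=\sum_{A\subseteq E(T)}(-1)^{\se(T)-|A|}g^*(A).
\]
The edges of $\bH$ that meet $V(T)$ are independent of $\bH^-$, and are within $o(1)$ of independent stars at the vertices of $T$. The signs sum to zero, so uniformly in $\bH^-$,
\[
\E[\Delta_T\nu(\bH)\mid\bH^-]=\sum_{A\subseteq E(T)}(-1)^{\se(T)-|A|}\,\E\big[\nu(\bH^-+A)-\nu(\bH^-+A^\circ)\mid\bH^-\big]+o(1).
\]
The hypergraph $\bH^-$ also satisfies \eqref{eq:regime}. Apply \eqref{eq:increments} to it, with the slow function of Lemma \ref{lem:slow}. Removing the truncation costs $O_T(1/M)$, because $\Delta_T\nu$ is bounded and $S_F/s_n$ has second moment $1$. Let $M\to\infty$.
\end{proof}

\subsection{Projection onto hypertrees}

\begin{proof}[Proof of Theorem \ref{thm:hajek}]
The orthogonal expansion of a symmetric function of the $\xi_f$ reads
\[
\nu(\bH)-\E\nu(\bH)=\sum_{F\ne\varnothing}\hat\nu(F)S_F,\qquad\hat\nu(F)=\E[\Delta_F\nu(\bH)],
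\]
where $F$ runs over isomorphism classes without isolated vertices. For fixed $F$ we have $\Var S_F\sim n^{\sv(F)}p^{\se(F)}/\aut(F)$. Put $V_F=\hat\nu(F)^2\Var S_F$. Parseval's identity gives
\[
\sum_F\se(F)V_F=p(1-p)\sum_f\E\big[(\Delta_f\nu)^2\big]\le p\binom nk=O(n).
\]
So the terms with $\se(F)>L$ contribute $O(n/L)$ to the variance. Only finitely many other terms remain.

Write $F=C\sqcup F'$, where $C$ is a component and $F'$ may be empty. Fix a copy of $C$ and let $\bH^-=\bH-V(C)$. Then
\[
\E\big[\Delta_C\nu(\bH)\,S_{F'}(\bH^-)\big]=\hat\nu(F)\,\|S_{F'}(\bH^-)\|_2^2,
\]
and therefore
\[
V_F=O\big(n^{\sv(C)}p^{\se(C)}\big)\cdot\bigg(\frac{\E[\Delta_C\nu(\bH)\,S_{F'}(\bH^-)]}{\|S_{F'}(\bH^-)\|_2}\bigg)^2.
\]
The ratio is bounded, by Cauchy--Schwarz. There are three cases.
\begin{itemize}
\item If some component $C$ is not a hypertree, then $V_F=O(1)$ by \eqref{eq:count}.
\item If $F$ is a disconnected hyperforest, then $\E S_{F'}=0$. The ratio tends to zero by Proposition \ref{prop:key}, so $V_F=o(n)$.
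\item If $F=T$ is a hypertree, then $\Var S_T=O(n)$, and the empty case of Proposition \ref{prop:key} gives $\hat\nu(T)\to\gamma_T$.
\end{itemize}
The theorem follows by orthogonality.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem \ref{thm:clt}]
The $S_T$ are orthogonal, and $\Var S_T/n\to(c\,(k-1)!)^{\se(T)}/\aut(T)$. A joint cumulant of $r$ of them is a sum over $r$-tuples of copies. A tuple contributes zero unless its union $F$ is connected, and then it contributes $O(p^{\se(F)})$. By \eqref{eq:count}, the cumulant is $O(n)$. So all cumulants of order $r\ge3$ of the variables $S_T/\sqrt n$ tend to zero, and these variables converge jointly to independent Gaussians.

Theorem \ref{thm:hajek} now gives both limits, with $\sigma^2$ as in \eqref{eq:sigma}. It is finite because $\Var\nu(\bH)=O(n)$. A new edge on $k$ isolated vertices increases $\nu$, so $\gamma\ge e^{-kc}$ and $\sigma^2\ge c\gamma^2/k>0$.
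\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fixed}]
Take $p=m/\binom nk$ and put $S=\se(\bH)-m$. This is the centered count of a single edge. By the preceding proof, $S/\sqrt n$ and $(\nu(\bH)-\E\nu(\bH)-\gamma S)/\sqrt n$ converge to independent Gaussians, the second with variance $\sigma^2-c\gamma^2/k$.

Build $\bH$ and $\bH_{n,m}$ from one random ordering of the $k$-sets. Then $\bH_{n,m}$ is independent of $S$, and $|\nu(\bH)-\nu(\bH_{n,m})|\le|S|$. Condition on $|S|\le\eps\sqrt n$, and let $n\to\infty$ and then $\eps\to0$. This shows that $(\nu(\bH_{n,m})-\E\nu(\bH))/\sqrt n$ has the stated limit. It is bounded in $L^2$, so its mean tends to zero and we may center at $\E\nu(\bH_{n,m})$.

For positivity we resample small components, as Bohman and Hofstad \cite{BH} do for the independence number. With high probability, $\Omega(n)$ components of $\bH_{n,m}$ are hypertrees with three edges. Given their vertex sets and all other components, they are independent and uniform. Each has matching number $1$ or $2$, according to whether its edges share a vertex, and both values have a fixed positive probability. So any fixed interval of length $\eps\sqrt n$ contains $\nu(\bH_{n,m})$ with probability $O(\eps)+o(1)$. The limit is therefore nondegenerate.
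\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
The limit exists by Proposition \ref{prop:optimal}. Let $\mu_n(c)=\E\nu(\bH)/n$ with $p=c/\binom{n-1}{k-1}$. Then $\mu_n'(c)=\E[\Delta_f\nu(\bH)]/k$. Theorem \ref{thm:hajek} holds for every sequence satisfying \eqref{eq:regime}, so $\mu_n'(c_n)\to\gamma(c)/k$ whenever $c_n\to c>0$. Hence $\gamma$ is continuous and $\mu_n'\to\gamma/k$ locally uniformly. Integrating in $c$ finishes the proof.
\end{proof}

\end{document}
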